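\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cox}{Cox}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title{Counting rational points on arbitrary smooth cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every smooth cubic surface over a number field has $O(B^{13/8})$ rational points of height at most $B$ outside its lines. When the Picard rank is one, the exponent can be taken to be $1.51$.
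\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X\subset\PP^3$ be a smooth cubic surface over a number field $k$, and let $U$ be the complement of its $27$ lines. Writing $H_k$ for the usual height relative to $k$, put
$$
N(U,k,B)=\#\{x\in U(k): H_k(x)\le B\}.
$$
Batyrev and Manin \cite{BM} predict that
\begin{equation}\label{BMconj}
N(U,k,B)=O_{\eps,X}(B^{1+\eps})
\end{equation}
for all $\eps>0$. This is open for every $X$ that has a rational point.

If $X$ contains three coplanar lines defined over $k$, the exponent $4/3+\eps$ is admissible. This is due to Heath-Brown \cite{HB1} for $k=\QQ$ and to Broberg \cite{Br1} in general. Browning and Swarbrick Jones \cite{BS} gave a simpler proof and treated del Pezzo surfaces of degrees $2$ and $4$ in the same way. All of these arguments sum over the fibres of a conic bundle, and most cubic surfaces have none. For general $X$ the exponent $4/3+\eps$ is known under a hypothesis on ranks of elliptic curves \cite{HB2,GH}. The best unconditional estimate valid for all $X$ over $\QQ$ is Salberger's \cite{Sal2}:
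\begin{equation}\label{sal}
N(U,\QQ,B)=O_\eps(B^{12/7+\eps}).
\end{equation}
For recent work on this method over number fields, see Liu \cite{Liu}. We lower the exponent in \eqref{sal}, with no assumption on $X$ or $k$.

\begin{theorem}\label{main}
For every smooth cubic surface $X$ over $k$,
$$
N(U,k,B)=O_X(B^{13/8}).
$$
\end{theorem}

The gain is greater for surfaces of Picard rank one. These contain no line or conic over $k$ and cannot be blown down over $k$.

\begin{theorem}\label{rankone}
If $\Pic X$ has rank one, then
$$
N(U,k,B)=O_X(B^{1.51}).
$$
\end{theorem}

If the rank exceeds one, some Galois orbit of lines consists of pairwise skew lines \cite[\S28]{Manin}. Four or five skew lines have at most two common transversals on $X$, and these exist and are skew. So we may take the orbit to have $1$, $2$, $3$ or $6$ elements, and Theorem \ref{main} follows from Theorem \ref{rankone} and the next result.

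\begin{theorem}\label{higher}
We have $N(U,k,B)=O_{X,\theta}(B^\theta)$ in the following cases:
\begin{enumerate}[(i)]
\item $X$ contains a line over $k$, and $\theta>8/5$;
\item $X$ has a Galois stable pair of skew lines but no line over $k$, and $\theta=1.59$;
\item $X$ has a Galois stable triple of skew lines but no line over $k$, and $\theta=1.49$;
\item $X$ has a Galois orbit of six skew lines, and $\theta=13/8$.
\end{enumerate}
\end{theorem}

By Segre's criterion (see \cite{CKS}), a diagonal cubic surface either has Picard rank one or can be written as $f(x_0,x_1)=cf(x_2,x_3)$. In the second case the lines $(x_0,x_1)=c^{1/3}(x_2,x_3)$ form a stable triple. Thus the exponent $1.51$ holds for every diagonal cubic surface without a rational line. For comparison, the circle method gives $3/2+\eps$ for diagonal surfaces over $\QQ$, assuming the Riemann hypothesis for Hasse--Weil $L$-functions \cite{HB3}.

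These results fall short of \eqref{BMconj}, and also of the exponent $4/3$. In contrast to \eqref{sal}, the implied constants depend on $X$.

The proofs use the determinant method of Bombieri and Pila \cite{BoP} and Heath-Brown \cite{HB4}. For Theorem \ref{rankone} we apply it to the projectivised universal torsor, an eightfold of degree $372$ on which the lifted points have height $O(B^{1/3})$. The use of universal torsors for counting goes back to Salberger \cite{Sal1}. The difficulty in high dimension is that points may cluster on subvarieties of small degree. We overcome it by imposing congruences of unequal strength in generic directions, and by bounding degrees from below in terms of the lines on the eightfold.

Section \ref{s:boxes} contains the general counting principle, Theorem \ref{principle}, and states two technical results. Theorems \ref{rankone} and \ref{higher} are deduced in Section \ref{s:cubic}. The first technical result, Theorem \ref{cell}, concerns determinants and is proved in Section \ref{s:det}. The second, Theorem \ref{degrees}, concerns subvarieties of the torsor and is proved in Section \ref{s:geom}.

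\section{Counting points in boxes}\label{s:boxes}

\subsection{Notation}
We assume that $X(k)\neq\emptyset$ and that $B$ is large, and we set
$$
R=B^{1/3},\qquad H=-K_X.
$$
Let $h=\log H_k$. Absolute values on finite extensions of $k$ are normalised so as to extend $h$. We fix a height $h_D$ for each divisor class $D$ that occurs. Conjugate classes have the same height on $X(k)$, up to $O(1)$. The symbol $\ll_v$ indicates a constant that depends on the place $v$ and equals $1$ for almost all $v$. Subvarieties are closed and irreducible over $\bar k$. The degree of a closed set is the sum of the degrees of its components.

\subsection{Boxes}
A \emph{chart} is a smooth affine $k$-variety $V\subset\mathbb A^M$ of dimension $n$ whose first $n$ coordinates $z_1,\dots,z_n$ define an \'etale map. Fix a chart and positive rational \emph{weights} $w_1,\dots,w_n$, with sum $|w|$. Fix also a small $\eta>0$, an integer $m>n/\eta$ and a positive integer $\nu$ such that every $\nu w_i$ is an integer. Implied constants may depend on these data. An \emph{auxiliary prime} is a prime of $k$ with norm in $(P,2P]$, where
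$$
P=R^{(1+\eta)/(m\nu)}.
$$

Let $\cS\subset V(k)$ be a finite set of points of logarithmic height $O(\log R)$. Each of them is integral at all but $O(1)$ auxiliary primes. Let $I$ be a set of auxiliary primes. Two points $y,y'\in\cS$ lie in the same \emph{$I$-box} if, for each $\fp\in I$, they are integral at $\fp$, have the same reduction, and satisfy
$$
z_i(y)\equiv z_i(y')\pmod{\fp^{\nu w_i}}\qquad(1\le i\le n).
$$
For $\#I$ bounded there are $O(P^{\nu|w|\#I})$ such boxes.

A subvariety $Z\subset V$ of positive dimension is \emph{$D$-sparse} if there is a proper closed subset $Z'\subset Z$ of degree at most $D$ with the following property. For each $y\in\cS\cap(Z\setminus Z')$ there are at most $D$ exceptional primes such that, for any set $I$ of $m$ other auxiliary primes, the intersection of $Z$ with the $I$-box of $y$ lies in a proper closed subset of $Z$ of degree at most $D$. We say that $Z$ is \emph{sparse} if $D$, and the size required of $R$, are bounded in terms of $\deg Z$ and the fixed data.

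\begin{theorem}\label{principle}
If every subvariety of $V$ of positive dimension is sparse, then
$$
\#\cS\ll R^{(1+\eta)^2|w|}.
$$
\end{theorem}

The proof changes the modulus one prime at a time. This idea comes from Salberger's treatment of surfaces \cite{Sal3}. Ramsey's theorem allows us to repeat it in each dimension.

\begin{proof}
We prove the following by descending induction on $r\le n$. There is a constant $\delta_r$ such that, for any fixed $\ell$, one can find a subset $\cS_r\subset\cS$ with $\#\cS_r\gg_\ell\#\cS$, and a set $\Pi$ of $\ell$ auxiliary primes at which all points of $\cS_r$ are integral, with this property: if $I\subset\Pi$ has $m+n-r$ elements and $\cB$ is an $I$-box, then $\cS_r\cap\cB$ lies in a closed set $V(\cB)$ of dimension at most $r$ and degree at most $\delta_r$. The case $r=0$ gives the theorem. The case $r=n$ follows from the pigeonhole principle.

Assume the statement for some $r\ge1$, and put $s=m+n-r$. Choose $D$ so that all subvarieties of positive dimension and degree at most $\delta_r$ are $D$-sparse. Let $J\subset\Pi$ have $s+1$ elements and let $\cB$ be a $J$-box. For each $s$-element subset $I\subset J$, let $\cB_I\supset\cB$ be the corresponding $I$-box. Consider all the components of all the sets $V(\cB_I)$, and let $V(\cB)$ be the union of:
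\begin{enumerate}[(a)]
\item the components of dimension less than $r$;
\item the intersections of two distinct components of dimension $r$;
\item for each component $Z$ of dimension $r$, the set $Z'$, together with one proper closed subset of $Z$ of degree at most $D$ containing $Z\cap\cB$, if there is one.
\end{enumerate}
This has dimension less than $r$, and its degree is at most a constant $\delta_{r-1}$ independent of $\#\Pi$.

Fix $y\in\cS_r$, and call $J$ \emph{good} if $y\in V(\cB)$ for the $J$-box $\cB$ of $y$. We claim that every set $\Pi'\subset\Pi$ of size $D+s+1$ contains a good $J$. Suppose not. By (a) and (b), for each $s$-element subset $I\subset\Pi'$ the point $y$ lies on exactly one component $Z_I$ of $V(\cB_I)$, of dimension $r$. By (b) this component is unchanged when one prime of $I$ is replaced by another. Hence $Z_I=Z$ is independent of $I$, and $y\notin Z'$ by (c). Now choose $J\subset\Pi'$ avoiding the exceptional primes for $y$ and $Z$. By sparseness and (c), this $J$ is good, a contradiction.

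By Ramsey's theorem, if $\#\Pi$ is large enough in terms of $\ell$, then $\Pi$ has a subset of size $\ell$ in which every $J$ is good. The same subset works for a positive proportion of the points $y$, and these form $\cS_{r-1}$.
\end{proof}

\subsection{Criteria for sparseness}\label{s:crit}
If $Z$ is not defined over $k$, it is sparse: take $Z'$ to be its intersection with a distinct conjugate. For the remaining $Z$ we use the following estimate, proved in Section \ref{s:det}.

\begin{lemma}\label{local}
Let $Z$ be defined over $k$, of dimension $r$ and degree at most $\delta$. Let $(z_i)_{i\in A}$ be a transcendence basis for $k(Z)$, and put $w_A=\prod_{i\in A}w_i$. There is a proper closed subset $Z'\subset Z$ of degree $O_\delta(1)$ such that, for each $y\in\cS\cap(Z\setminus Z')$, all but $O_\delta(1)$ auxiliary primes $\fp$ have the following property. If $y_1,\dots,y_N\in Z$ lie in the $\{\fp\}$-box of $y$, and $f_1,\dots,f_N$ are $\fp$-integral sections of a fixed line bundle on $V$, then
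$$
-\log\|\det(f_i(y_j))\|_\fp\ge\Big((1+\eta)\frac r{r+1}(r!\,w_AN)^{1/r}-O(1)\Big)\frac{N\log R}m .
$$
\end{lemma}

\begin{corollary}\label{large}
Let $\phi$ be a fixed embedding of $V$ in a projective space, with $h(\phi(y))\le b\log R+O(1)$ on $\cS$. Then $Z$ is sparse if
\begin{equation}\label{eq:large}
w_A\deg\phi(Z)\ge(1+1/r)^rb^r.
\end{equation}
\end{corollary}

\begin{proof}
Choose $N=\deg\phi(Z)D^r/r!+O_\delta(D^{r-1})$ monomials of degree $D$ that are independent on $\phi(Z)$. Evaluate them at $N$ points of $Z$ in an $I$-box, where $I$ consists of $m$ primes allowed by Lemma \ref{local}. If the determinant is non-zero, the product formula gives
$$
\big((1+\eta)bD-O_\delta(1)\big)N\log R\le bDN\log R+O_{\delta,D}(1).
$$
This is false when $D$ and then $R$ are large. So all such determinants vanish, and some form of degree $D$ vanishes on the points of $Z$ in the box without vanishing on $Z$.
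\end{proof}

In our applications $V$ has a smooth morphism $\pi:V\to U$ which is injective on $\cS$. Subvarieties contained in a fibre of $\pi$ are then trivially sparse. Those of degree greater than a suitable constant $\delta_0$ satisfy \eqref{eq:large} for any $A$. For all others we may assume that
\begin{equation}\label{generic}
A=\{1,\dots,r\}.
\end{equation}
To see this, note that a general polynomial of large degree on an affine variety is non-constant on every curve of bounded degree. Indeed such curves form a family of bounded dimension, while constancy on one of them imposes arbitrarily many conditions. Take $z_1$ to be the pullback of such a polynomial from an affine open subset of $U$. Then choose $z_2,\dots,z_n$ successively in the same way on the total space. For $j\le r$ the function $z_j$ is non-constant on the components of the fibres of $(z_1,\dots,z_{j-1})|_Z$, which gives \eqref{generic}. The coordinates can be made \'etale at any given point, so finitely many such charts cover the total space. We treat each chart separately, without further comment.

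\subsection{Cells}
Let $E_1,\dots,E_\ell$ be a Galois stable set of skew lines, possibly empty. Let $X\to X'$ contract them to points $p_1,\dots,p_\ell$. For $x\in U(k)$ and a place $v$ of a splitting field, let $\lambda_{i,v}(x)$ be the local height of $x$ with respect to $E_i$, defined using two linear forms that cut out $E_i$. A \emph{cell} is a set of points on which all the finite $\lambda_{i,v}$, and the integer parts of all the archimedean ones, are fixed. It has \emph{size} $\sigma\ge0$ if
$$
\sum_i h_{E_i}(x)=\sigma\log R+O(1)
$$
on it. The finite data amount to one integral ideal for each orbit of lines, in the field of definition of a member of the orbit. The product of their norms is $O(R^\sigma)$. Hence there are $O(R^{\sigma+\eps})$ cells of size at most $\sigma$. Since the lines are disjoint,
\begin{equation}\label{disjoint}
\sum_v\max_i\lambda_{i,v}(x)=\sigma\log R+O(1).
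\end{equation}

\begin{theorem}\label{cell}
Let $L$ be a very ample class on $X'$, and let $V\subset U$ be a chart. Suppose that $\cS$ lies in one cell of size $\sigma=O(1)$, and that $h_L\le b\log R+O(1)$ on $\cS$. The following hold uniformly in the cell.
\begin{enumerate}[(i)]
\item $V$ is sparse if $\frac23\sqrt{L^2}\,(\sqrt{w_1w_2}+\sigma)\ge b$.
\item Let $C\subset X'$ be a geometrically integral curve over $k$ on which $z_1$ is non-constant, and put $\delta=L\cdot C$. Suppose that every member of $|C|$ has multiplicity at most $\mu$ at each $p_i$, and that $C$ has height at least $R^a$ as a point of $|C|$. Then $C\cap V$ is sparse if
$$
\frac\delta2\Big(w_1+\frac\sigma\mu\Big)+\frac{aL^2}{2\delta}\ge b.
$$
\end{enumerate}
\end{theorem}

\subsection{The universal torsor}\label{s:cox}
Over $\bar k$, the ring $\Cox(X)$ is generated by sections $x_E$ defining the $27$ lines \cite{BP}. We give these degree one. The ideal of relations is generated by quadrics \cite{LV}. The ring is factorial \cite{EKW} and Gorenstein of dimension $9$, with canonical module generated in degree $3$ \cite{Popov,HK}. Put
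$$
Y=\operatorname{Proj}\Cox(X)\subset\PP^{26}.
$$
Listing the effective classes of degree at most $3$ gives the Hilbert function $1,27,297,1939$. The symmetric $h$-vector is therefore $(1,18,90,154,90,18,1)$, and $\deg Y=372$.

Let $Y^\circ\subset Y$ be the open set where the cubic forms of class $H$ do not all vanish. It is the quotient of the universal torsor by scalars, and its complement has codimension at least two. The map $\pi:Y^\circ\to X$ is a torsor under a torus of dimension $6$.

\begin{theorem}\label{degrees}
Suppose that $\Pic X$ has rank one, and give $Y$ the $k$-structure defined by a universal torsor. There is a dense open set $U_0\subset U$ with the following property. Let $Z\subset Y$ be a subvariety over $k$, of dimension $r\ge1$, which meets $\pi^{-1}(U_0)$. Then either $\pi(Z\cap Y^\circ)$ is dense in a singular irreducible plane section of $X$, or $\deg Z\ge d_r$, where
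$$
(d_1,\dots,d_8)=(2,4,5,12,26,57,372,372).
$$
\end{theorem}

\section{Counting points on cubic surfaces}\label{s:cubic}

\subsection{Singular plane sections}\label{s:nodal}
A geometrically integral curve of degree $d$ in $\PP^3$ has $O(B^{2/d+\eps})$ points of height at most $B$, uniformly in the curve \cite{HB4,Br2}. In particular we may replace $U$ by any dense open subset.

Call $x\in U(k)$ \emph{special} if it lies on a singular, geometrically integral plane section over $k$ whose plane has height at most $B$. Such a plane is tangent to $X$ at a point $x_0\in U(k)$, and $H_k(x_0)\ll B^{1/2}$ because the Gauss map is a morphism given by quadrics. If $\theta_X$ denotes the infimum of the admissible exponents for $N(U,k,B)$, there are therefore $O(B^{\theta_X/2+2/3+\eps})$ special points of height at most $B$.

Suppose that the other points number $O(B^\theta)$, for some $\theta>4/3$. Then $\theta_X\le\max\{\theta,\theta_X/2+2/3\}$, whence $\theta_X\le\theta$ and $N(U,k,B)\ll B^\theta$. So we may discard the special points.

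Having done so, suppose that $w_1\ge1$. Then every $Z$ over $k$ with $\pi(Z)$ dense in a singular irreducible plane section $C$ is sparse. For either $Z$ contains no point of $\cS$, or $C$ has height at least $R^3$. In the second case $C$ is sparse for $\pi(\cS)$, by Theorem \ref{cell}(ii) with $X'=X$, $\sigma=0$ and $a=b=\delta=L^2=3$. Here we use a chart on $U$ with first coordinate $z_1$ and weights $(w_1,1/\nu)$. Since $\pi$ maps boxes into boxes, $Z$ is sparse too.

\subsection{Proof of Theorem \ref{rankone}}
By \cite{CS}, finitely many universal torsors suffice to lift all of $X(k)$. Fix one of them, $\cT$, and let $T$ be its N\'eron--Severi torus. Since $X$ is proper and $T$ is connected, $\cT(\mathbf A_k)=T(\mathbf A_k)\Omega$ for a compact set $\Omega$. The quotient of $T$ by the scalars is anisotropic. Hence $T(\mathbf A_k)$ is the product of $T(k)$, a compact set, and the positive real scalars embedded diagonally at the infinite places.

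Thus each point $x$ that lifts to $\cT(k)$ has a lift in $\rho\Omega'$, with $\rho>0$ and $\Omega'$ a fixed compact set. The coordinates of $x$ are cubic forms in the $x_E$ with no common zero on $\cT$, so $H_k(x)\asymp\rho^{3[k:\QQ]}$. The image $y\in Y(k)$ of the lift therefore satisfies
$$
H_k(y)\ll\rho^{[k:\QQ]}\ll R.
$$

Let $\cS$ consist of one such $y$ for each non-special $x\in U_0(k)$ of height at most $B$ that lifts to $\cT(k)$. Take the weights
$$
w=(1,\ 0.689,\ 0.689,\ 0.454,\ 0.454,\ 0.454,\ 0.3945,\ 0.3945).
$$
In the following table the first row is rounded down and the second is rounded up.
$$
\begin{array}{c|cccccccc}
r&1&2&3&4&5&6&7&8\\ \hline
d_rw_1\cdots w_r&2&2.756&2.373&2.586&2.544&2.532&6.519&2.571\\
(1+1/r)^r&2&2.250&2.371&2.442&2.489&2.522&2.547&2.566
\end{array}
$$
By Theorem \ref{degrees}, Section \ref{s:nodal}, \eqref{generic} and Corollary \ref{large} with $b=1$, every subvariety is sparse. Since $|w|=4.529$, Theorem \ref{principle} gives $\#\cS\ll R^{4.53}=B^{1.51}$ for small $\eta$. \qed

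\subsection{Proof of Theorem \ref{higher}(i)--(iii)}
Contract the given lines to obtain a del Pezzo surface $X'$ of degree $d\in\{4,5,6\}$, and take $L=-K_{X'}$. In a cell of size $\sigma$ we have $b=3+\sigma$. The blow-up of $X'$ at $p_i$ is a del Pezzo surface of degree at least $3$, on which $L-2E_i$ is nef. We may therefore take $\mu=\lfloor\delta/2\rfloor$. Put
$$
t=\frac{3(3+\sigma)}{2\sqrt d}-\sigma.
$$
By Theorem \ref{cell}, the surface is sparse if $w_1w_2\ge t^2$. A curve of degree $\delta$ is sparse if $w_1\ge6/\delta$, and for $\delta=3$ it suffices that $w_1\ge2-\sigma/3$. Lines on $X'$ do not meet $U$.

When every subvariety is sparse, the cells of size close to $\sigma$ contribute
\begin{equation}\label{cost}
O(R^{\sigma+w_1+w_2+\eps}).
\end{equation}
Here we divide the range of $\sigma$ into finitely many short intervals, and round the weights up to fixed rational numbers on each.

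\emph{Case} (i). Suppose first that $\sigma\ge3/5$. Then the image of $x$ under the conic bundle $|H-E_1|$ has height $O(R^{12/5})$. By \cite[Thm.~2.2]{BS}, applied to this one fibration as in \cite[\S3.3]{BS}, such points number $O(R^{24/5+\eps})$.

Now let $\sigma\le3/5$. If $X'$ contains a smooth conic over $k$, then \cite[Thm.~1.1]{BS} gives $O(R^{18/5+\eps})$ points. Otherwise $\delta\ge3$, and we take $w_1=w_2=t=(9-\sigma)/4>2$. The exponent in \eqref{cost} is $(9+\sigma)/2\le24/5$, as required.

In the other two cases $X$ has no line over $k$. It therefore has no Galois invariant conic class $F$, since $H-F$ would be a line. The same is then true of $X'$. A geometrically integral curve $C\subset X'$ of degree $\delta<d$ has $C^2=\delta-2$, by adjunction and the Hodge index theorem. So $L-C$ has degree $d-\delta$ and square $d-\delta-2$. If $C$ is defined over $k$, it follows that $\delta\notin\{1,2,d-2,d-1\}$.

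\emph{Case} (ii). Here $d=5$ and $\delta\ge5$. For $\sigma\le17/8$ we take $w_1=w_2=t>6/5$, and then $\sigma+2t<4.76$.

For $\sigma\ge17/8$ we use instead the cells attached to the five common transversals of $E_1$ and $E_2$. These lines have sum $3H-2E_1-2E_2$, so the new cells have size $\sigma'\le9-2\sigma\le19/4$. Let $f:X\to\PP^1$ be the conic bundle $|H-E_1|$, which is defined over a quadratic extension and contracts each transversal. Then
$$
2h(f(x))\le\tfrac12(3+\sigma')\log R+O(1).
$$
Given a cell, choose a prime $\fp$ at which its local heights vanish, with norm $\asymp R^u$, where $u=\max\{0,(3-\sigma')/2\}+\eps$. Let $x,x'$ lie in the cell and be congruent modulo $\fp$. By \eqref{disjoint}, the product of the local distances between $f(x)$ and $f(x')$ is $O(R^{-\sigma'-u})$. Liouville's inequality forces $f(x)=f(x')$. But $f$ and its conjugate together embed $U$ in $\PP^1\times\PP^1$, so $x=x'$. Each cell thus has $O(R^{2u})$ points, and the total is $O(R^{19/4+3\eps})$.

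\emph{Case} (iii). The quadric through the three lines meets $X$ in a second stable triple of skew lines. The six lines have sum $2H$, so on using one triple or the other we may assume that $\sigma\le3$. Now $d=6$, and $\delta=3$ or $\delta\ge6$. Take $w_1=2-\sigma/3\ge1$ and $w_2=t^2/w_1$. The function $\sigma+w_1+w_2$ is convex, and it is less than $4.46$ at both $\sigma=0$ and $\sigma=3$. \qed

\subsection{Proof of Theorem \ref{higher}(iv)}
Here $X'=\PP^2$. Let $L$ be the class of a line and put $\alpha=H-L$. The invariant classes are generated by $H$ and $\alpha$, with $H\cdot\alpha=0$ and $\alpha^2=-2$. In particular, every curve over $k$ has degree divisible by $3$. The six lines have sum $2H-3\alpha$, and the other half of their double six has sum $2H+3\alpha$. By symmetry it suffices to count points with $h_\alpha(x)\ge0$.

Suppose first that $\sigma\le21/5$. Apply Theorem \ref{cell} with $b=1+\sigma/3$, $\mu=\delta$ and
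$$
w_1=2-\sigma/3,\qquad w_2=\max\{0,(3-\sigma)/2\}+\eps .
$$
Every subvariety is sparse, and $\sigma+w_1+w_2\le24/5+\eps$. This is satisfactory.

The remaining points fall into $O(\log B)$ sets, on each of which $h_\alpha=a\log R+O(1)$ for some $0\le a\le3/5$. Let $V$ be the complement of the zero section in the line bundle $\alpha$ over $U$, with tautological section $\lambda$. By the finiteness of the class number and the unit theorem, we can lift each $x$ to $V(k)$ so that $\|\lambda\|_v\asymp_v\rho_v$. Here $\rho_v=1$ at the finite places, and $\rho_v=R^{-a/s_k}$ at each of the $s_k$ infinite places.

We give all three coordinates the weight $w=1.623$. Since $w<13/8$, it remains to prove that every subvariety is sparse.

\emph{The threefold.} For $|s|\le D$, Riemann--Roch gives
$$
h^0(DH+s\alpha)\ge\tfrac12(3D^2-2s^2).
$$
For $D\le|s|\le3D/2$ we have $h^0(DH+s\alpha)\ge\frac12(3D-2|s|)^2$. This follows from the identity $DH-s\alpha=(3D-2s)L+(s-D)\sum E_i$ and symmetry. The sections $f\lambda^{-s}$, with $f\in H^0(DH+s\alpha)$, therefore provide $N=\frac52D^3+O(D^2)$ independent sections of $\pi^*(DH)$. We take equally many for $s$ and $-s$, so that the factors $\rho_v^{-s}$ cancel in their determinant. The proof of Corollary \ref{large} now applies with degree $15$ and $b=3$. As $15w^3>4^3$, the threefold is sparse.

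For proper subvarieties we use the embedding $\phi:V\to\PP^9$ given by
$$
\lambda H^0(H-\alpha)\oplus H^0(H)\oplus\lambda^{-1}H^0(H+\alpha),
$$
for which $b=18/5$. Then \eqref{eq:large} holds for curves of degree at least $5$ and for surfaces of degree at least $12$. Complete $V$ to a $\PP^1$-bundle over $X$, with sections $S_0$ and $S_\infty$. The hyperplane class of $\phi$ is $\Theta=\pi^*H+S_0+S_\infty$. We have $\Theta^2\cdot S_\infty=1$, and $\Theta^2\cdot\pi^*C=4H\cdot C$ for any divisor $C$.

\emph{Surfaces.} The closure of a surface $Z$ over $k$ has class $eS_\infty+\pi^*C_0=eS_0+\pi^*C_\infty$, where $e\ge0$ and $C_0$, $C_\infty$ are its intersections with $S_0$, $S_\infty$. These are effective divisors over $k$, and $C_0-C_\infty\sim e\alpha$. If $C_0=0$, then $H\cdot C_\infty=0$, so $C_\infty=0$ and $e=0$, which is absurd. Hence $\deg\phi(Z)=e+4H\cdot C_0\ge12$.

\emph{Curves.} Suppose that $Z$ maps with degree $e$ onto a curve $C$. Then $\deg\phi(Z)$ is the sum of $e\deg C$ and the number of zeros and poles of $\lambda$ on the smooth complete model of $Z$. If this is less than $5$, then $e=1$, $\deg C=3$, and there is at most one zero or pole. A twisted cubic has $\alpha\cdot C=\pm2$, so $C$ is a plane cubic and $\alpha$ is trivial on its normalisation. But $H^0(C,\alpha)=0$, because $H^0(X,\alpha)=H^1(X,-L)=0$. So $C$ is singular, and $Z$ is sparse by Section \ref{s:nodal}. \qed

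\section{Determinants}\label{s:det}

\subsection{Proof of Lemma \ref{local}}
Consider the polynomials of degree at most $\delta$ that vanish on $\cS\cap Z$. If one of them does not vanish on $Z$, we let it define $Z'$ and there is nothing to prove. Otherwise they are exactly the polynomials of degree at most $\delta$ that vanish on $Z$. By Cramer's rule this space has a basis of logarithmic height $O_\delta(\log R)$. It generates the ideal of $Z$ at every smooth point, as one sees by projecting $Z$ onto hypersurfaces.

Let $Z'$ be the locus where $(z_i)_{i\in A}$ is not \'etale on $Z$. It has degree $O_\delta(1)$. For $y\notin Z'$, some $M-r$ basis polynomials and the $z_i$ with $i\in A$ have a non-zero Jacobian determinant at $y$. This number has logarithmic height $O_\delta(\log R)$. So for all but $O_\delta(1)$ auxiliary primes $\fp$ it is a unit, and $y$ and the polynomials are integral.

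Fix such a prime and trivialise the line bundle at the reduction of $y$. By the implicit function theorem, on the points of $Z$ congruent to $y$ each $f_j$ is an integral power series in the variables $z_i-z_i(y)$, $i\in A$. On expanding the determinant, only terms involving $N$ distinct monomials survive. Its $\fp$-adic order is therefore at least the sum of the $N$ smallest values of $\nu\sum_{i\in A}a_iw_i$, for integers $a_i\ge0$. This sum is
$$
\frac{\nu r}{r+1}(r!\,w_AN)^{1/r}N+O(N).
$$
The lemma follows from the definition of $P$. \qed

\subsection{Proof of Theorem \ref{cell}}
We filter sections by their order of vanishing at the points $p_i$. Such filtrations are familiar in Diophantine approximation; see McKinnon and Roth \cite{MR}.

We begin with (ii). Only finitely many classes $C$ have bounded degree, so we fix one. For large $D$, let $W=H^0(X',DL)$, with fixed norms at all places. Let $W_{i,j}$ be the subspace of sections vanishing to order at least $j$ at $p_i$. For a non-zero section $f$ of $\mathcal O(C)$, put
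$$
W_f=W/fH^0(DL-C),
$$
with the quotient norms. These spaces form a vector bundle on $|C|$, of rank $N=\delta D+O(1)$ and degree $N'=h^0(DL-C)=\frac12L^2D^2+O(D)$. So for $f$ defined over $k$, the Arakelov degree of $W_f$ is $N'h(f)+O_D(1)$.

Let $f$ define our curve, and let $x_1,\dots,x_N$ be points of it in one $I$-box. Here $I$ consists of $m$ primes allowed by Lemma \ref{local}. If the evaluation map $\ev$ from $W_f$ to the sum of the fibres of $DL$ at these points is invertible, the product formula gives
\begin{equation}\label{product}
N'h(f)\le DNb\log R+\sum_v\log\|\det\ev\|_v+O_D(1).
\end{equation}

For every $f\ne0$ over $\bar k$, the image of $W_{i,j}$ in $W_f$ has codimension at most the length of $\mathcal O_{p_i}/(f,\mathfrak m_{p_i}^j)$, which is at most $\mu j$. Hence the minors of size $N-\mu j$ of the map $W_{i,j}\to W_f$ have no common zero on the projective space $|C|$. By the Nullstellensatz, the largest of them has norm $\gg_v1$, uniformly in $f$. So at each place $W_f$ has a subspace of codimension $\mu j$ whose elements lift to $W_{i,j}$ with norm increased by a factor $\ll_v1$.

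A section $g\in W_{i,j}$ satisfies $\|g(x)\|_v\ll_v\|g\|_ve^{-j\lambda_{i,v}(x)}$. Therefore all but $\mu j$ singular values of $\ev$ are $\ll_ve^{-j\lambda_{i,v}}$, and
$$
\|\det\ev\|_v\ll_v\exp\Big(-\Big(\frac{N^2}{2\mu}-O(N)\Big)\max_i\lambda_{i,v}\Big).
$$
At the primes in $I$ the $\lambda_{i,v}$ vanish, because the points are integral on a chart in $U$. There we use Lemma \ref{local} instead, lifting an orthonormal basis of $W_f$ to integral sections. With \eqref{disjoint}, the inequality \eqref{product} becomes
$$
\frac{aL^2}{2\delta}+\frac\delta2\Big((1+\eta)w_1+\frac\sigma\mu\Big)\le b+O(1/D)+O_D(1/\log R).
$$
This is false for large $D$ and $R$. So $\ev$ is never invertible, and a non-zero element of $W_f$ vanishes at all points of $C$ in the box. This proves (ii).

For (i) we use $W$ itself, so that $N=\frac12L^2D^2+O(D)$. Now $W_{i,j}$ has codimension at most $j(j+1)/2$, and $N^2/2\mu$ is replaced by $\frac23\sqrt{2N}\,N$. Invertibility would give
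$$
\tfrac23\sqrt{L^2}\big((1+\eta)\sqrt{w_1w_2}+\sigma\big)\le b+O(1/D)+O_D(1/\log R),
$$
and we conclude as before. \qed

\section{Subvarieties of the torsor}\label{s:geom}

In this section we prove Theorem \ref{degrees}. We work over $\bar k$ until the last subsection, and write $\Theta$ for the hyperplane class on $Y$.

\subsection{Lines through a general point}

\begin{lemma}\label{lines}
There is a dense open set $U_0\subset U$ such that the following hold whenever $x=\pi(y)\in U_0$.
\begin{enumerate}[(i)]
\item Every line on $Y$ through $y$ maps birationally to a conic or to a singular irreducible plane section of $X$.
\item The scheme $\Gamma_y\subset\PP(T_yY)=\PP^7$ of lines through $y$ is a smooth irreducible non-hyperelliptic curve of genus $3$, embedded by a complete linear system of degree $10$.
\end{enumerate}
\end{lemma}

\begin{proof}
For general $x$, the tangent plane section at $x$ is nodal. Moreover, for each line $E_0$, the conic of class $H-E_0$ through $x$ meets $E_0$ in two distinct points, which lie on no other line. We assume this.

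A line $\Lambda\ni y$ induces a morphism $g:\Lambda\to X$. At $p\in\Lambda$, compare $\Lambda$ with a local lift of $g$ to the universal torsor. They differ by a meromorphic map to the torus, whose order at $p$ is a class $\gamma_p\in\Pic X$. Thus
$$
\operatorname{ord}_p(x_E)=\gamma_p\cdot E+\operatorname{ord}_p(g^*E)
$$
for all $E$. The integer $\gamma_p\cdot H$ is the common order of vanishing at $p$ of the cubic forms of class $H$. It is positive if $p\notin Y^\circ$, and $\gamma_p=0$ otherwise. Each $x_E$ has one zero on $\Lambda$, so
$$
H=g_*\Lambda+\sum_p\gamma_p.
$$
If $g$ were constant, each $\gamma_p$ would be nef. A non-zero nef class has degree at least $2$, so some $\gamma_p$ would equal $H$. All the $x_E$ would then vanish at $p$, which is impossible. Nor can $g(\Lambda)$ be a line, since $x\in U$. This leaves two cases.

\emph{(a) $g_*\Lambda=H$.} Then $\Lambda\subset Y^\circ$, and $g$ is the normalisation of a singular irreducible plane section.

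\emph{(b) $g_*\Lambda=H-E_0$.} Then $\gamma_p=E_0$ at a single point $p$. As $E_0^2=-1$, we must have $g(p)\in E_0$. The coordinates vanishing at $p$ are exactly those of the ten lines meeting $E_0$. Inverting $x_{E_0}$ turns $\Cox(X)$ into a Laurent polynomial ring over the Cox ring of the quartic surface obtained by contracting $E_0$. The $16$ generators of the latter are non-zero at $p$, so $Y$ is smooth at $p$.

This proves (i). Conversely, suppose we are given $g$ as in (a), or $(g,p)$ as in (b), together with a point above $x$. Lift $g$ to the torsor over an affine line, omitting $p$ in case (b). The $x_E$ become polynomials of degree at most one, and the torus lets us make the lift pass through $y$. The resulting line is unique, since the zero of each $x_E$ and its value at $y$ are prescribed.

All lines through $y$ lie in the smooth locus of $Y$. There $-K_Y=3\Theta$, because this holds on $Y^\circ$. The lines in the smooth locus that are not free sweep out a non-dense set \cite[II.3]{Kollar}, which is invariant under the torus. After shrinking $U_0$, all lines through $y$ are therefore free. Hence $\Gamma_y$ is smooth of pure dimension $-K_Y\cdot\Lambda-2=1$.

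Projection from $x$ makes the blow-up of $X$ at $x$ a double plane, branched along a smooth quartic $Q$. Singular plane sections through $x$ correspond to tangent lines to $Q$. Thus $\Gamma_y$ is birational to the dual curve of $Q$, and so $\Gamma_y\cong Q$.

In each case $g$ is an immersion at $y$. So the linear projection $\PP(T_yY)\dashrightarrow\PP(T_xX)$ is defined along $\Gamma_y$, and its degree there is $\deg\Gamma_y$. The line $\PP(T_xX)$ is an ordinary bitangent of $Q$. Since $Q$ has class $12$, exactly $12-2=10$ other tangents pass through a general point of it. Hence $\deg\Gamma_y=10$.

Finally we show that $\Gamma_y$ spans $\PP^7$. Parametrise the conic in (b) so that $x$ corresponds to $0$, and let $p_1,p_2$ be the parameters of its points on $E_0$. In logarithmic coordinates, the tangent vectors at $y$ of the two resulting lines differ by $\pm(1/p_1-1/p_2)(E_0\cdot E)_E$. As $E_0$ varies, these differences span the tangent space to the fibre of $\pi$. Since $\Gamma_y$ also maps onto $\PP(T_xX)$, it spans $\PP^7$. By Riemann--Roch the linear system is complete.
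\end{proof}

\subsection{A lower bound for the degree}

\begin{lemma}\label{bound}
Let $Z\subset Y$ have dimension $r$, with $2\le r\le7$, and let $y\in\pi^{-1}(U_0)$ be a smooth point of $Z$. Let $\ell$ be the length of the finite scheme $\Delta=\Gamma_y\cap\PP(T_yZ)$. Then $\deg Z\ge2^r-\ell$.
\end{lemma}

\begin{proof}
In affine coordinates centred at $y$, write each quadric containing $Y$ as $q_1+q_2$, with $q_i$ homogeneous of degree $i$. The $q_1$ cut out $T_yY$, and the $q_2$ cut out $\Gamma_y$ in $\PP(T_yY)$. The common zero set of the $q_1$ on $Y$ is thus the cone over $\Gamma_y$. This is an irreducible surface, and it is not contained in $Z$ because $\Gamma_y$ spans $\PP^7$.

Blow up $Z$ at $y$, with exceptional divisor $E_y=\PP(T_yZ)$. Since $q_1=-q_2$ on $Z$, the $q_1$ define a subsystem of $|\Theta-2E_y|$. Its base locus has dimension at most one, and its base scheme on $E_y$ is $\Delta$. So $r-1$ general members meet in an effective $1$-cycle $G$ with no component in $E_y$, and
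$$
\Theta\cdot G=\deg Z,\qquad E_y\cdot G=2^{r-1}.
$$
The contribution to $E_y\cdot G$ from the points of $\Delta$ is the sum of the Hilbert--Samuel multiplicities of $\Delta$ in $E_y$. This equals $\ell$, because $\Delta$ lies on a smooth curve and is therefore a local complete intersection.

Write $G=G_1+G_2$, where $G_1$ is the part supported in the base locus. Then $E_y\cdot G_1\le\ell$, $(\Theta-E_y)\cdot G_1\ge0$ and $(\Theta-2E_y)\cdot G_2\ge0$. Hence $\deg Z\ge2E_y\cdot G-E_y\cdot G_1\ge2^r-\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{degrees}}
Shrinking $U_0$, we may suppose that it is defined over $k$. Since $\Pic X$ has rank one, every curve on $X$ over $k$ has degree divisible by $3$. In particular no line or conic class has a Galois orbit of size $1$ or $2$.

The case $r=8$ was noted in Section \ref{s:cox}. If $r=7$, then $Z$ is a hypersurface section of $Y$, because $\Cox(X)$ is factorial. The case $r=1$ follows from Lemma \ref{lines}(i).

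For $3\le r\le6$ we apply Lemma \ref{bound}. The line bundle $\mathcal O_{\Gamma_y}(1)(-\Delta)$ has degree $10-\ell$ and at least $8-r$ independent sections. On a non-hyperelliptic curve of genus $3$, a line bundle with $5$, $4$, $3$ or $2$ independent sections has degree at least $7$, $6$, $4$ or $3$ respectively. So $\ell\le3,4,6,7$, which gives $\deg Z\ge5,12,26,57$.

Finally let $r=2$, and suppose that $\deg Z\le3$. By Lemma \ref{lines}(ii), no plane in $Y$ meets $\pi^{-1}(U_0)$. As $Y$ is cut out by quadrics, $Z$ is therefore neither a plane nor a cubic surface in a $\PP^3$. It is a quadric, or a cubic scroll in a $\PP^4$, possibly a cone. Choose a ruling. It is defined over $k$ if $\deg Z=3$, and over an extension of degree at most $2$ if $\deg Z=2$. Its general line cannot map to a conic, so it maps to a singular irreducible plane section. If $Z$ does not dominate $X$, we are done.

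Suppose then that $Z$ dominates $X$, with degree $e$. The singular point of the plane section lies in $U$, and it moves along a curve $C_0$ which is not a line. Thus $\deg C_0\ge2$, and $\deg C_0\ge3$ if the ruling is defined over $k$. In both cases $\deg C_0\ge\deg Z$. The Gauss map is given by quadrics, so a general point of $X$ lies on the planes of at least $2\deg C_0$ members of the ruling. Hence
\begin{equation}\label{lower}
e\ge2\deg Z.
\end{equation}

For two skew lines $E,E'$, the coordinates $x_E$ and $x_{E'}$ have a common zero $p\in Z$, and $p\notin Y^\circ$. So all sections of $H$, and hence of $2H$, vanish at $p$. If $E_1,E_2,E_3$ are coplanar, the conic classes $H-E_i$ have sum $2H$. For one of them, therefore, all sections vanish at $p$. There are $45$ coplanar triples and each line belongs to $5$, so at least $9$ lines $E$ have the property that $H^0(H-E)$ vanishes at $p$. At most $6$ lines are pairwise skew, so two of these meet.

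The corresponding conic classes $F,F'$ satisfy $F\cdot F'=2$. General sections of $F$ and $F'$ are quadratic forms whose common zero set on $Z$ contains $2e$ isolated points of $Y^\circ$, and also the point $p$. B\'ezout's inequality gives $2e<4\deg Z$, contradicting \eqref{lower}. \qed

\end{document}
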